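\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\iso}{{\rm Iso}}
\newcommand{\cal}{\mathcal}
\newcommand{\act}{\curvearrowright}

\begin{document}

\title[Polynomial automorphisms of the plane]{Polynomial automorphisms of the plane and measure equivalence rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a countable field of characteristic zero. We show that the group of automorphisms of $k[x,y]$ with Jacobian one is measure equivalence rigid, and that so is the full automorphism group if $k$ is finitely generated. The measure equivalence class of either group determines $k$. It follows that all free ergodic probability-measure-preserving actions of the former group are W$^*$-superrigid.
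\end{abstract}

\maketitle

\section{Introduction}

Two countable groups are called measure equivalent (ME) if they have commuting measure-preserving actions on one measure space, each with a fundamental domain of finite measure (see Definition \ref{defn-me}). This notion, due to Gromov, is the counterpart for groups of orbit equivalence between actions on probability spaces. The survey \cite{furman-survey} gives an account of both. A countable group $\Gamma$ is called {\it ME rigid} if every countable group ME to $\Gamma$ is virtually isomorphic to $\Gamma$, that is, isomorphic to it up to finite index subgroups and finite kernels.

Furman \cite{furman-mer} determined the ME class of a lattice in a simple Lie group of higher rank. Examples of ME rigid groups include most mapping class groups \cite{kida-mer}, ${\rm Out}(F_N)$ with $N\geq 3$ \cite{gh}, and Higman groups on at least five generators \cite{hh}. Kida \cite{kida-ama}, \cite{kida-ex} proved rigidity theorems for amalgamated free products whose two factors are themselves rigid. Our aim is to determine the ME class of the group of polynomial automorphisms of the affine plane. By the theorem of Jung \cite{jung} and van der Kulk \cite{vdk}, this group is an amalgam of the affine group and a solvable group. It is known to be algebraically rigid: in characteristic zero, its automorphisms are inner up to field automorphisms. This is due to D\'eserti \cite{deserti} for uncountable fields and to Kraft and Stampfli \cite{ks} for algebraically closed fields. As far as we know, its ME class has not been determined for any infinite field.

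We fix notation for the statements. All fields in this paper have characteristic zero. For a field $k$, let $G^*(k)$ be the group of ring automorphisms of $k[x,y]$, let $G(k)$ be the subgroup of $k$-algebra automorphisms, and let $S(k)$ be the subgroup of $G(k)$ of automorphisms with Jacobian determinant one. By an {\it intermediate group over $k$} we mean a group $\Gamma$ with $S(k)\leq \Gamma\leq G(k)$.

\begin{thm}\label{thm-rigid}
Let $k$ be a countable field.
\begin{enumerate}
\item[(i)] The group $S(k)$ is ME rigid. More precisely, any countable group ME to $S(k)$ has a homomorphism into $G^*(k)$ whose kernel is finite and whose image contains $S(k)$ with finite index.
\item[(ii)] If $k$ is finitely generated, for example a number field, then every intermediate group over $k$ is ME rigid. In particular, so is $G(k)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm-class}
Let $\Gamma$ and $\Lambda$ be intermediate groups over countable fields $k$ and $k'$, respectively. They are ME if and only if there is a ring isomorphism $\theta\colon k[x,y]\to k'[x,y]$ such that $\theta\Gamma\theta^{-1}\cap\Lambda$ has finite index in both $\theta\Gamma\theta^{-1}$ and $\Lambda$. In particular, $G(k)$ and $G(k')$ are ME if and only if $k$ and $k'$ are isomorphic, and the same holds for $S(k)$ and $S(k')$.
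\end{thm}

\begin{thm}\label{thm-w}
Let $k$ be a countable field. Let $S(k)\act X$ and $\Lambda\act Y$ be free ergodic measure-preserving actions on standard probability spaces, where $\Lambda$ is any countable group. If the two actions are orbit equivalent, or merely if $L^\infty(X)\rtimes S(k)$ and $L^\infty(Y)\rtimes\Lambda$ are isomorphic, then the two actions are conjugate.
\end{thm}

All three theorems are deduced from the fact that any coupling of two intermediate groups maps equivariantly into the set of ring isomorphisms (Theorem \ref{thm-coup}). The assumption on $k$ in Theorem \ref{thm-rigid} (ii) cannot be omitted (Proposition \ref{prop-sharp}). The following groups are covered by these results.
\begin{itemize}
\item The automorphism group of the first Weyl algebra over $k$, which is isomorphic to $S(k)$ by \cite{ml-weyl}.
\item The automorphism group of the free associative $k$-algebra of rank two, which is isomorphic to $G(k)$ by \cite{cz} and \cite{ml-free}.
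\item For a set $\Pi$ of primes, the group of automorphisms of $\mathbb{Q}[x,y]$ whose Jacobian lies in the group generated by $\Pi$. These groups are ME rigid and mutually non-ME.
\end{itemize}

The proofs in \cite{kida-mer}, \cite{gh} and \cite{hh} pass from a coupling to automorphisms of a graph, and then show or use that the graph has only the obvious automorphisms. We also begin by producing isomorphisms of Bass-Serre trees. However, the tree has many automorphisms not induced by $G^*(k)$, even if one records which finite sets of vertices have infinite stabilizer. Nor can one appeal to rigidity of the factors, since one of them is amenable. We instead use the invariant measure a second time. It allows us to extend these isomorphisms from the tree over $k$ to the tree over $k(t)$, in a way which respects the $k$-forms of $k(t)[x,y]$. An algebraic argument then shows that only ring isomorphisms have such an extension.

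The plan of the paper is the following. Section \ref{sec-tree} describes the tree and the fixed point sets of infinite subgroups. In Section \ref{sec-coup}, we obtain isomorphisms of trees from a coupling. They are extended over $k(t)$ in Section \ref{sec-form}, and are shown to come from ring isomorphisms in Section \ref{sec-ext}. The theorems above are proved in Section \ref{sec-rigid}.

\section{The tree of coordinates}\label{sec-tree}

\subsection{Terminology}

Let $k$ be a field. A pair $(f,g)$ with $k[f,g]=k[x,y]$ is called a {\it coordinate system}, and its entries are called {\it coordinates}. The coordinate systems with the same first entry as $(f,g)$ are the pairs $(f,sg+P(f))$ with $s\in k^\times$ and $P\in k[X]$. We call the vector spaces
\[[f]=k+kf,\qquad [f,g]=k+kf+kg\]
a {\it line} and a {\it plane}, respectively. Let $T(k)$ be the graph whose vertices are the lines and planes, where each line is joined to the planes containing it. The stabilizer of a plane in $G(k)$ is the affine group $k^2\rtimes GL(2,k)$, and that of a line is solvable.

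The theorem of Jung and van der Kulk says that $T(k)$ is a tree. The group $S(k)$ acts transitively on its edges, and is generated by the substitutions
\begin{equation}\label{eq-gen}
(x,y)\mapsto (x,y+P(x)),\qquad (x,y)\mapsto (x+P(y),y),\qquad P\in k[X].
\end{equation}
These form two divisible groups, so $S(k)$ has no proper subgroup of finite index.

For two fields $k$ and $k'$, let $I(k,k')$ be the set of ring isomorphisms from $k[x,y]$ onto $k'[x,y]$. Each of them maps $k$ onto $k'$, and thus induces an isomorphism from $T(k)$ onto $T(k')$. Simplicial maps between such trees are always required to send lines to lines and planes to planes.

For a plane $v=[f,g]$, let $N_v$ be the group of translations $(f,g)\mapsto (f+a,g+b)$ with $a,b\in k$. For a line $\ell=[f]$, let $U_\ell(k)$ be the group of automorphisms $(f,g)\mapsto(f,g+b)$ with $b\in k$. These subgroups of $S(k)$ depend only on $v$ and $\ell$, and $N_v$ is the union of the groups $U_\ell(k)$ with $\ell\subset v$.

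Two planes of the form $[f,g]$ and $[f,g+P(f)]$ with $\deg P=2$ are called {\it quadratic neighbors}. Let $\cal{Q}_v$ consist of $v$ and its quadratic neighbors. For a line $\ell$, we put
\[\cal{P}_\ell=\bigcup_{v\supset\ell}\cal{Q}_v,\]
and define $T_\ell$ as the union of $\cal{P}_\ell$ and the ball of radius two about $\ell$. This is a subtree of diameter six, whose set of planes is $\cal{P}_\ell$. For a group $H$ and a set $F$ of vertices, $H_F$ denotes the pointwise stabilizer.

\subsection{Fixed point sets}

Computations of the following kind go back to Lamy \cite{lamy}.

\begin{lem}\label{lem-fix}
The following assertions hold:
\begin{enumerate}
\item[(i)] The fixed point set of any non-trivial element of $U_\ell(k)$ is $T_\ell$.
\item[(ii)] Let $\Gamma$ be an intermediate group over $k$ and $F$ a non-empty set of vertices. Then $\Gamma_F$ is infinite if and only if $F\subset T_\ell$ for some line $\ell$.
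\item[(iii)] The ball of radius two about $\ell$ contains a finite set $F_\ell$ whose pointwise stabilizer in $G(k)$ is $U_\ell(k)$. In particular, that of $F_{[x]}\cup F_{[y]}$ is trivial.
\item[(iv)] The group $G^*(k)$ acts faithfully on $T(k)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\ell=[f]$ and let $\tau\in U_\ell(k)$ be non-trivial. It acts on each plane containing $\ell$ as a translation, so it fixes the ball of radius two. Let $[g]$ be a line at distance two from $\ell$, and write $\tau g=g+b$ with $b\neq 0$. A plane $[g,f+P(g)]$ is fixed if and only if $P(X+b)-P(X)$ has degree at most one, that is, $\deg P\leq 2$. If $\deg P=2$, then $\tau$ acts on this plane modulo constants as a non-trivial unipotent map, and fixes no line in it other than $[g]$.

(ii) The ``if'' part follows from (i). Suppose that $\Gamma_F$ is infinite, and let $Y$ be its fixed subtree. If $Y$ has no two planes at distance four, then all its planes contain a common line $\ell$, and $Y$ lies in a ball of radius two about a line. Otherwise, we may assume that $Y$ contains $[y,x+P(y)]$ and $[x,y+Q(x)]$, where $n=\deg P$ and $m=\deg Q$ are at least two. Any element of $\Gamma_F$ then has the form $(x,y)\mapsto(ax+c,by+d)$ with $a=b^n$ and $b=a^m$. Only finitely many pairs $(a,b)$ satisfy these equations. Hence $\Gamma_F$ contains a non-trivial translation, and (i) applies.

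(iii) For $\ell=[y]$, take the vertices $[x]$, $[y]$, $[x+y]$, $[y,x+y^2]$ and $[y,x+y^3]$. An element fixing the first three has the form $(x,y)\mapsto(ax+c,ay+d)$. The fourth vertex forces $a=1$, and the fifth then forces $d=0$.

(iv) If $\theta\in G^*(k)$ acts trivially, then $\theta x\in ax+k$ and $\theta y\in by+k$ for some $a,b\in k^\times$. Since $[x+sy]$ is fixed, we have $\theta(s)b=sa$ for all $s\in k$. Thus $\theta\in G(k)$, and (iii) applies.
\end{proof}

\begin{lem}\label{lem-rec}
Let $\phi$ be a bijection from the planes of $T(k)$ onto those of $T(k')$. Suppose that for any finite set $F$ of planes, $G(k)_F$ is infinite if and only if $G(k')_{\phi(F)}$ is infinite. Then there is a unique isomorphism $\bar\phi\colon T(k)\to T(k')$ with $\phi(\cal{P}_\ell)=\cal{P}_{\bar\phi(\ell)}$ for every line $\ell$.
\end{lem}

\begin{proof}
The set $\cal{Q}_v$ contains planes at distance two from $v$ in every direction. It follows that
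\begin{equation}\label{eq-inc}
\cal{Q}_v\subset\cal{P}_\ell\quad\text{if and only if}\quad \ell\subset v.
\end{equation}
In particular, $\cal{P}_\ell\subset\cal{P}_m$ implies $\ell=m$, and $\cal{Q}_v\subset\cal{Q}_w$ implies $v=w$.

The pointwise stabilizer of a non-empty set of planes is Zariski closed in an affine group, and hence equals that of a finite subset. By Lemma \ref{lem-fix} (ii), the sets $\cal{P}_\ell$ are therefore the maximal sets of planes all of whose finite subsets have infinite stabilizer. This defines $\bar\phi$ on lines.

Let $\ell$ and $m$ be distinct lines, and let $v$ be the neighbor of $\ell$ in the direction of $m$. We claim that any $w\in\cal{P}_\ell\cap\cal{P}_m$ lies in $\cal{Q}_v$. This is clear if the geodesic from $\ell$ to $w$ passes through $v$. Otherwise, the geodesic from $m$ to $w$, whose length is at most three, is $m,v,\ell,w$, and the claim follows from $w\in\cal{P}_m$. If $m\subset v$, then we have $\cal{P}_\ell\cap\cal{P}_m=\cal{Q}_v$. The sets $\cal{Q}_v$ are thus the maximal ones among these intersections. This defines $\bar\phi$ on planes, and \eqref{eq-inc} shows that $\bar\phi$ is an isomorphism.
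\end{proof}

\section{Couplings and isomorphisms of trees}\label{sec-coup}

\begin{defn}\label{defn-me}
A {\it coupling} of countable groups $\Gamma$ and $\Lambda$ is a standard Borel space $\Sigma$ with a non-zero $\sigma$-finite measure $m$ and a measure-preserving action of $\Gamma\times\Lambda$, such that each of $\Gamma$ and $\Lambda$ acts freely with a Borel fundamental domain of finite measure. The two groups are {\it ME} if they have a coupling.
\end{defn}

We disregard null sets. By ergodic decomposition, ME groups have an ergodic coupling \cite{furman-mer}. We refer to \cite{ar} for amenability of actions and groupoids, and use the following three facts.
\begin{enumerate}
\item[(A1)] Suppose that a countable group acts on a countable tree $T$ with $\partial T\neq\emptyset$, with finitely many orbits of vertices and amenable edge stabilizers. Let $\partial_2T$ be the space of subsets of $\partial T$ with one or two points. Then the action on $\partial_2T$ is amenable for any quasi-invariant probability measure \cite[Theorem 3.2 and Corollary 3.4]{kida-ex}.
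\item[(A2)] A non-singular action having an amenable quotient action is amenable \cite[Corollary C]{aeg}.
\item[(A3)] Let $H\times M$ act on a non-null measure space $\Omega$, preserving the measure, so that each factor acts freely with a fundamental domain and $\Omega/M$ has finite measure. If $M\act\Omega/H$ is amenable, then $H$ is amenable.
\end{enumerate}
For (A3), note that $M\ltimes(\Omega/H)$ and $H\ltimes(\Omega/M)$ are restrictions of $(H\times M)\ltimes\Omega$ to sets meeting every orbit. The action $H\act\Omega/M$ is therefore amenable, and it preserves a finite measure.

In this section and the next, $k$ and $k'$ are countable fields, $\Gamma$ and $\Lambda$ are intermediate groups over them, and $(\Sigma,m)$ is a coupling of $\Gamma$ and $\Lambda$. We put $T=T(k)$ and $T'=T(k')$. The set $\iso(T,T')$ of isomorphisms is a Polish space under pointwise convergence.

\begin{prop}\label{prop-tree}
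There is a Borel map $\Phi\colon\Sigma\to\iso(T,T')$ with
\[\Phi(\gamma\lambda z)=\lambda\Phi(z)\gamma^{-1}\]
for all $\gamma\in\Gamma$, $\lambda\in\Lambda$ and a.e.\ $z\in\Sigma$.
\end{prop}

To prove this, we use fixed point maps as in \cite[Section 5.1]{kida-ex}. Let $H$ be a subgroup of $\Gamma$. An {\it $H$-section} is an $H$-invariant and $\Lambda$-equivariant Borel map from an $(H\times\Lambda)$-invariant subset of $\Sigma$ into a $\Lambda$-space. By exhaustion, there are countably many $H$-sections $s_i$, valued in the vertices of $T'$, such that every vertex-valued $H$-section $s$ satisfies
\[s(z)\in\Theta_H(z):=\{\,s_i(z)\mid s_i\text{ is defined at }z\,\}\]
for a.e.\ $z$ in its domain. The vertices on the geodesic between two sections are again given by sections. Hence $\Theta_H(z)$ is a subtree, possibly empty. We also have
\[\Theta_{\gamma H\gamma^{-1}}(\gamma\lambda z)=\lambda\Theta_H(z).\]

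\begin{lem}\label{lem-sub}
Let $F$ be a finite set contained in $\Theta_H(z)$ for all $z$ in a set of positive measure. If $H$ is infinite (resp.\ non-amenable), then so is $\Lambda_F$.
\end{lem}

\begin{proof}
Choose sections $s_w$, $w\in F$, such that the set $\Omega$ of all $z$ with $s_w(z)=w$ for every $w\in F$ has positive measure. It is $(H\times\Lambda_F)$-invariant, and two of its points in one $\Lambda$-orbit are in one $\Lambda_F$-orbit. Thus $\Omega/\Lambda_F$ has finite measure. If $\Lambda_F$ is finite, then $\Omega$ has finite measure, and $H$ is finite. The other assertion follows from (A3).
\end{proof}

The next lemma rests on an argument of Adams \cite{adams}; compare \cite[Section 4]{kida-ex}. A non-empty bounded set of vertices has a center, which is a vertex or an edge. In the latter case we take the plane on that edge, so that the center is always a vertex.

\begin{lem}\label{lem-plane}
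For each plane $v$ of $T$, the set $\Theta_{\Gamma_v}(z)$ consists of a single plane for a.e.\ $z$.
\end{lem}

\begin{proof}
The group $N=N_v$ is infinite, abelian and normal in $\Gamma_v$. By Lemmas \ref{lem-sub} and \ref{lem-fix} (ii), $\Theta_N(z)$ has diameter at most six. Where it is non-empty, its center defines a $\Gamma_v$-section. Let $\Sigma_0$ be the $(\Gamma_v\times\Lambda)$-invariant set where it is empty, and suppose $m(\Sigma_0)>0$.

The union of the vertex set of $T'$ and $\partial T'$ has a natural compact metrizable topology \cite[Section 8]{bow}. Since $N$ is amenable, there is an $N$-section on $\Sigma_0$ valued in probability measures on this space. For any such section $z\mapsto\mu_z$, the vertices are $\mu_z$-null for a.e.\ $z$. Indeed, otherwise the center of the set of vertices of largest mass would lie in $\Theta_N(z)$. Moreover, $\mu_z$ is supported on at most two points. Otherwise, the median of three distinct ends would push the restriction of $\mu_z^3$ to a non-zero finite measure on the vertices, with the same contradiction.

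Thus there exist $N$-sections on $\Sigma_0$ valued in non-empty finite subsets of $\partial T'$, and all of them are valued in $\partial_2T'$. Since the union of two of them is again one, there is a largest one. It is a $\Gamma_v$-section because $N$ is normal. We obtain a $\Lambda$-equivariant map from $\Sigma_0/\Gamma_v$ into $\partial_2T'$. Edge stabilizers in $\Lambda$ are solvable, so (A1)--(A3) imply that $\Gamma_v$ is amenable. This is absurd because $\Gamma_v$ contains $SL(2,\mathbb{Z})$.

The subtree $\Theta_{\Gamma_v}(z)$ is therefore non-empty for a.e.\ $z$. By Lemma \ref{lem-sub}, it contains no line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-tree}]
Let $\phi_z(v)$ be the plane in Lemma \ref{lem-plane}. We have $\phi_{\gamma\lambda z}=\lambda\phi_z\gamma^{-1}$. Exchanging $\Gamma$ and $\Lambda$, we obtain maps $\phi^*_z$ from the planes of $T'$ into those of $T$.

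Fix planes $v$ and $w$, and let $\Omega$ be the set of $z$ with $\phi_z(v)=w$. As in Lemma \ref{lem-sub}, $\Omega/\Lambda_w$ has finite measure. The map $z\mapsto\phi^*_z(w)$ sends it to a finite $\Gamma_v$-invariant measure on the planes of $T$. Every plane other than $v$ has an infinite $\Gamma_v$-orbit, so $\phi^*_z(w)=v$ a.e.\ on $\Omega$. By symmetry, $\phi_z$ and $\phi^*_z$ are mutually inverse.

If $F$ is a finite set of planes, then $\phi_z(F)\subset\Theta_{\Gamma_F}(z)$. By Lemmas \ref{lem-sub} and \ref{lem-fix} (ii) and by symmetry, $\phi_z$ satisfies the assumption of Lemma \ref{lem-rec} for a.e.\ $z$. The map $\Phi(z)=\bar\phi_z$ is Borel and equivariant by the characterization in that lemma.
\end{proof}

\section{Forms}\label{sec-form}

In this section, we extend the isomorphisms $\Phi(z)$ to the tree over the rational function field $L=k(t)$.

\subsection{Admissible pairs and forms}

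Let $K$ be an extension of $k$. We regard $T(k)$ as a subtree of $T(K)$ by extension of scalars. A coordinate system $(f,g)$ of $K[x,y]$ is called {\it admissible} if its Jacobian lies in $k^\times$. The ring $A=k[f,g]$ is then called a {\it $k$-form} of $K[x,y]$. Equivalently, $A=\gamma(k[x,y])$ for some $\gamma\in S(K)$. The subtree $\gamma T(k)$ consists of the $K$-spans of the lines and planes of $A$, and is denoted by $T(A)$. These subtrees are analogous to the $k$-sublines of a projective line over $K$, studied in chain geometry \cite{benz}.

Two forms $A$ and $B$ are {\it adjacent along} a line $\ell$ of $T(A)$ if $B=\tau A$ for some $\tau\in U_\ell(K)$. For $c\in L$, we put $W_c=k[X+c]\subset L[X]$.

\begin{lem}\label{lem-conn}
The following assertions hold:
\begin{enumerate}
\item[(i)] For any $c\in L$, the space $L[X]$ is the sum of the $W_d$ with $d\in L\setminus(c+k)$.
\item[(ii)] Any two admissible pairs in $L[x,y]$ are connected by finitely many of the following moves:
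\begin{enumerate}
\item[(M1)] Replace $(f,g)$ by another basis of $kf+kg$.
\item[(M2)] Replace $(f,g)$ by $(f+a,g+b)$ with $a,b\in L$.
\item[(M3)] Replace $(f,g)$ by $(f,g+P(f))$ with $P\in k[X]$.
\end{enumerate}
In particular, any two $k$-forms of $L[x,y]$ are connected by a chain of adjacent forms.
\end{enumerate}
\end{lem}

\begin{proof}
The leading term of $(X+d)^{n+1}-X^{n+1}$ is $(n+1)dX^n$. By induction on the degree, the sum of all $W_d$ is $L[X]$. For $P\in k[X]$ of degree $n$, we have
\[\sum_{j=0}^{n+1}(-1)^j\binom{n+1}{j}P(X+c+jt)=0.\]
This proves (i). Using (M2), (M3) and (M2), we can replace $(f,g)$ by $(f,g+Q(f))$ for any $Q\in W_d$, and hence for any $Q\in L[X]$. Since the substitutions \eqref{eq-gen} over $L$ generate $S(L)$, assertion (ii) follows.
\end{proof}

\begin{defn}\label{defn-ext}
An isomorphism from $T$ onto $T'$ is {\it extendable} if there exist
\begin{itemize}
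\item an extension $K'$ of $k'$ in which $k'$ is algebraically closed;
\item an injective simplicial map $\varphi\colon T(L)\to T(K')$ extending the isomorphism; and
\item an injective map $A\mapsto A'$ from $k$-forms of $L[x,y]$ to $k'$-forms of $K'[x,y]$,
\end{itemize}
satisfying the following two conditions:
\begin{enumerate}
\item[(E1)] We have $k[x,y]'=k'[x,y]$, and $\varphi(T(A))=T(A')$ for every form $A$.
\item[(E2)] If $A$ and $B$ are adjacent along $\ell$, then $A'$ and $B'$ are adjacent along $\varphi(\ell)$.
\end{enumerate}
\end{defn}

\subsection{Construction of extensions}

\begin{prop}\label{prop-ext}
Let $\Phi$ be the map in Proposition \ref{prop-tree}. Any Borel subset $Z$ of $\iso(T,T')$ with $m(\Phi^{-1}(Z))>0$ contains an extendable isomorphism.
\end{prop}

\begin{proof}
Fix a free ultrafilter $\omega$ on $\mathbb{N}$, and let $K=k^\omega$ and $K'=(k')^\omega$ be the ultrapowers. Since a non-zero polynomial has finitely many roots, $k$ and $k'$ are algebraically closed in them. Choosing $t\in K\setminus k$, we regard $L$ as a subfield of $K$. A polynomial over $K$ is represented by a sequence of polynomials over $k$ of bounded degree. This gives compatible embeddings $S(K)\subset S(k)^\omega$ and $T(K)\subset T^\omega$, under which $U_\ell(K)=U_\ell(k)^\omega$ for each line $\ell$ of $T$. The same applies to $k'$.

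Let $F$ be a finite set of vertices of $T'$. If $\lambda=(\lambda_n)\in G(k')^\omega$ maps $F$ into $T'$, then it agrees on $F$ with some $\lambda_n$. Therefore
\begin{equation}\label{eq-std}
\lambda F\subset T'\quad\text{implies}\quad\lambda\in G(k')\cdot(G(k')_F)^\omega.
\end{equation}
Taking $F$ with trivial stabilizer, we see that a form is determined by its tree. This holds for $k$-forms as well.

Enumerate $S(L)$ as $\gamma_1,\gamma_2,\ldots$, and represent $\gamma_j$ by a sequence $(\gamma_{j,n})_n$ in $S(k)\leq\Gamma$. Let $D$ be a fundamental domain for $\Lambda$ meeting $\Phi^{-1}(Z)$ in positive measure. For $\gamma\in\Gamma$ and $z\in D$, let $\gamma\cdot z$ be the point of $D$ in $\Lambda\gamma z$. This action preserves $m|_D$. Since $\nu=\Phi_*(m|_D)$ is a finite measure on a Polish space, there are compact sets $C\subset Z$ and $C_j$ with
\[\nu(C)>0,\qquad \nu(\iso(T,T')\setminus C_j)<2^{-j}\nu(C).\]
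For each $n$, we can thus choose $z_n\in D$, at which $\Phi$ is equivariant, such that $\Phi(z_n)\in C$ and $\Phi(\gamma_{j,n}^{-1}\cdot z_n)\in C_j$ for all $j$. Putting $\varphi_n=\Phi(z_n)$, we obtain $\lambda_{j,n}\in\Lambda$ with
\[\varphi_n\in C,\qquad \lambda_{j,n}^{-1}\varphi_n\gamma_{j,n}\in C_j.\]

Let $\varphi=(\varphi_n)\colon T^\omega\to(T')^\omega$. The ultraproduct of a sequence in a compact subset of $\iso(T,T')$ agrees on $T$ with its limit along $\omega$, and so maps $T$ onto $T'$. It follows that $\varphi|_T$ belongs to $C$, and that
\begin{equation}\label{eq-trans}
\text{for each }\gamma\in S(L),\text{ there is }\lambda\in G(k')^\omega\text{ with }\varphi(\gamma T)=\lambda T'.
\end{equation}

Let $A$ be a $k$-form of $L[x,y]$. Suppose that $\varphi(T(A))=T(A')$ for a form $A'=\lambda(k'[x,y])$ with $\lambda\in S(K')$, as is the case for $A=k[x,y]$. Let $B$ be adjacent to $A$ along $\ell$. By \eqref{eq-trans}, we have $\varphi(T(B))=\lambda_1T'$ for some $\lambda_1\in G(k')^\omega$. By Lemma \ref{lem-fix} (i), the ball of radius two about $\ell$ in $T(A)$ is contained in $T(B)$. Hence the ball of radius two about $\varphi(\ell)$ in $\lambda T'$ is contained in $\lambda_1T'$. Putting $\ell_0=\lambda^{-1}\varphi(\ell)$, we get $\lambda_1^{-1}\lambda F_{\ell_0}\subset T'$. By \eqref{eq-std} and Lemma \ref{lem-fix} (iii), we have $\lambda_1T'=\lambda\tau T'$ for some $\tau\in U_{\ell_0}(K')$. Thus $\varphi(T(B))=T(B')$ for a form $B'$ adjacent to $A'$ along $\varphi(\ell)$.

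By Lemma \ref{lem-conn}, the form $A'$ is defined for every $A$, and (E1) and (E2) hold. The map $A\mapsto A'$ is injective because $\varphi$ is injective. Since the trees $T(A)$ cover $T(L)$, we have $\varphi(T(L))\subset T(K')$.
\end{proof}

\section{Extendable isomorphisms}\label{sec-ext}

This section is purely algebraic and is devoted to the following result.

\begin{thm}\label{thm-ext}
Every extendable isomorphism from $T(k)$ onto $T(k')$ is induced by an element of $I(k,k')$.
\end{thm}

We fix $K'$, $\varphi$ and $A\mapsto A'$ as in Definition \ref{defn-ext}. We will lift $\varphi$ from lines to coordinates, first modulo $k'$ and then exactly. The symbol $\equiv$ denotes equality modulo the additive group $k'$. Note that every element of $K'\setminus k'$ is transcendental over $k'$.

\subsection{Lifts modulo constants}

\begin{lem}\label{lem-a}
There are a field isomorphism $\sigma\colon k\to k'$ and an injective $\sigma$-semilinear map $u\colon L/k\to K'/k'$ with the following property. For each admissible pair $(f,g)$, there is an admissible pair $(f',g')$ in $K'[x,y]$, unique modulo $k'$, such that
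\begin{gather}
\varphi[rf+sg]=[\sigma(r)f'+\sigma(s)g']\quad\text{for }(r,s)\in k^2\setminus\{0\},\label{eq-a1}\\
k[f+a,g+b]'=k'[f'+u(a),g'+u(b)]\quad\text{for }a,b\in L.\label{eq-a2}
\end{gather}
We call $(f',g')$ the image of $(f,g)$. A move (M1) with matrix $M$ changes the image by $\sigma(M)$. A move (M2) adds $(u(a),u(b))$ to it. A move (M3) replaces it by $(rf',g'+P_1(f'))$ for some $r\in(k')^\times$ and $P_1\in k'[X]$.
\end{lem}

\begin{proof}
We first consider a single pair $(f,g)$. By (E1), we can choose generators $f'$, $g'$ of $k[f,g]'$ with $\varphi[f]=[f']$, $\varphi[g]=[g']$ and $\varphi[f+g]=[f'+g']$. They are unique modulo $k'$ up to a common scalar. The equation $\varphi[f+sg]=[f'+\sigma(s)g']$ defines a bijection $\sigma\colon k\to k'$ fixing $0$ and $1$.

Applying (E2) along $[g]$ and $[f]$, we can write
\[k[f+a,g+b]'=k'[f'+u_1(a,b),g'+u_2(a,b)]\]
with unique $u_1(a,b),u_2(a,b)\in K'/k'$. Condition (E2) also shows that $u_1$ depends only on $a$, that $u_2$ depends only on $b$, and, when applied along $[f+sg]$, that $u_1+\sigma(s)u_2$ depends only on $a+sb$. Therefore
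\[u_1(a+sb)=u_1(a)+\sigma(s)u_2(b)\quad\text{for }a,b\in L,\ s\in k.\]
It follows that $u:=u_1=u_2$ is additive and satisfies $u(sb)=\sigma(s)u(b)$. Its kernel is $k$ because $A\mapsto A'$ is injective. In particular $u\neq 0$, and so $\sigma$ is additive and multiplicative. We have proved \eqref{eq-a1} and \eqref{eq-a2}, with $(f',g',u)$ unique up to a common scalar.

By Lemma \ref{lem-conn} (ii), it remains to show that $\sigma$ and $u$ can be kept under each move. For (M1) and (M2), the pairs in the statement clearly satisfy \eqref{eq-a1} and \eqref{eq-a2}. A move (M3) changes neither the form nor the line $[f]$. We can thus scale the data for $(f,g+P(f))$ so that the image is $(rf',g'+P_1(f'))$. Since $k[f,g+b]=k[f,g+P(f)+b]$ for every $b\in L$, the map $u$ is then unchanged. So is $\sigma$, which is determined by $u$.
\end{proof}

From now on, we identify $k'$ with $k$ through $\sigma$.

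\begin{lem}\label{lem-b}
The class of $f'$ modulo $k$ depends only on the coordinate $f$. For each admissible pair $(f,g)$, the formula
\[\psi_{f,g}(Q)=(g+Q(f))'-g'\]
defines an additive map $\psi_{f,g}\colon L[X]\to K'[f']/k$, which sends $W_c$ into $k[f'+u(c)]/k$ for every $c\in L$.
\end{lem}

\begin{proof}
Fix $(f,g)$ and its image $(f',g')$. By Lemma \ref{lem-conn} (i), the pairs $(f+c,g+Q(f))$, with $c\in L$ and $Q\in L[X]$, are connected by two operations: changing $c$, and adding an element of $W_c$ to $Q$. These are moves (M2) and (M3). By Lemma \ref{lem-a}, the image of such a pair has the form
\[\bigl(\rho(Q)^{-1}(f'+h(Q,c)),\ g'+\psi(Q)\bigr),\]
where $\rho(Q)\in k^\times$, $h(Q,c)\in K'/k$ and $\psi(Q)\in K'[f']/k$. Moreover, for $d\in L$ and $P\in W_c$, we have
\begin{equation}\label{eq-b}
\begin{gathered}
h(Q,d)=h(Q,c)+\rho(Q)u(d-c),\qquad h(Q+P,c)=h(Q,c),\\
\psi(Q+P)-\psi(Q)\in k[f'+h(Q,c)]/k.
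\end{gathered}
\end{equation}
The lines $[g+Q(f)+P(f)]$ with $P\in W_c$ are exactly the lines at distance two from $[f]$ in the tree of $k[f+c,g+Q(f)]$. By (E1), they are mapped onto the corresponding set in the image tree. We can therefore choose $P\in W_c$ so that the last difference in \eqref{eq-b} has degree three in $f'$.

Let $c,d\in L$ satisfy $d-c\notin k$, and take $P\in W_c$ and $R\in W_d$. Let $e$ represent $u(d-c)$, and let $Y$ represent $f'+h(Q,c)$. Then $Y$ and $e$ are algebraically independent over $k$. By \eqref{eq-b},
\begin{align*}
D_0&:=\psi(Q+P)-\psi(Q)\in k[Y],\\
D_1&:=\psi(Q+R)-\psi(Q)\in k[Y+r_1e],& r_1&=\rho(Q),\\
D_2&:=\psi(Q+P+R)-\psi(Q+P)\in k[Y+r_2e],& r_2&=\rho(Q+P),\\
D_3&:=\psi(Q+P+R)-\psi(Q+R)\in k[Y+r_3e],& r_3&=\rho(Q)-\rho(Q+R),
\end{align*}
and $D_0\equiv D_1-D_2+D_3$. Applying the operator $\prod_{i=1}^3(\partial_e-r_i\partial_Y)$ on $k[Y,e]$, we get $r_1r_2r_3\,\partial_Y^3D_0=0$. Choosing $P$ with $\deg D_0=3$, we conclude that $r_3=0$.

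Thus $\rho$ is invariant under addition of every $W_d$, and $\rho(Q)=\rho(0)=1$ for all $Q$. By \eqref{eq-b}, the element $h(Q,c)-u(c)$ is then unchanged by both operations, and hence is zero. In particular, the first entry of the image of $(f,g+Q(f))$ is $f'$. Together with the rule for (M1), this proves the first assertion. We also have $\psi=\psi_{f,g}$, and the assertion on $W_c$ follows from \eqref{eq-b}.

Finally, $D_3-D_0\equiv D_2-D_1$ lies in $k[Y]\cap k[Y+e]=k$. For $P\in W_c$, the difference $\psi(Q+P)-\psi(Q)$ is therefore unchanged when an element of $W_d$ with $d\notin c+k$ is added to $Q$. By Lemma \ref{lem-conn} (i), it equals $\psi(P)$. Since the $W_c$ span $L[X]$, the map $\psi$ is additive.
\end{proof}

\subsection{Exact lifts}

The next lemma starts with Hua's argument for recovering multiplication from addition and inversion \cite{hua}.

\begin{lem}\label{lem-c}
After multiplying $u$ and all $f'$ by one scalar in $k^\times$, we can embed $L$ in $K'$ over $k$ so that $u$ is induced by the inclusion. Each coordinate $f$ of $L[x,y]$ then has a unique lift $\widehat f\in f'+k$ such that
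\begin{equation}\label{eq-c}
(g+af)'\equiv g'+a\widehat f
\end{equation}
for every admissible pair $(f,g)$ and every $a\in L$. We have $\widehat{f+c}=\widehat f+c$ for $c\in L$.
\end{lem}

\begin{proof}
Fix an admissible pair $(f,g)$ and put $\psi=\psi_{f,g}$. Since $[g+af]$ lies in $[f,g]$, its image lies in $[f',g']$. Hence $\psi(aX)\in\beta(a)f'+K'$ for an additive map $\beta\colon L\to K'$, which is the identity on $k$. Let $\tilde\beta$ be the corresponding map for $(g,f)$. The equality $[g+af]=[f+a^{-1}g]$ gives $\beta(a)\tilde\beta(a^{-1})=1$ for $a\neq0$. For $a\neq 0,1$, we apply $\tilde\beta$ to
\[(a-a^2)^{-1}=a^{-1}+(1-a)^{-1}\]
and obtain $\beta(a-a^2)=\beta(a)(1-\beta(a))$. Thus $\beta$ preserves squares, and is a field embedding.

We have $\psi(X^2)\equiv p(f')$ for some $p\in k[X]$. Its degree $n$ is at least two, because $[g+f^2]$ is not adjacent to $[f,g]$ and $\varphi$ preserves distances. Let $r$ be its leading coefficient. For $c\in L$, Lemma \ref{lem-b} gives
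\begin{equation}\label{eq-sq}
\psi((X+c)^2)\equiv p(f')+\psi(2cX)+u(c^2)\in k[f'+u(c)].
\end{equation}
The coefficient of $(f')^{n-1}$ in this element is therefore congruent to $nru(c)$. If $n\geq3$, that coefficient lies in $k$, which is impossible for $c\notin k$. Hence $n=2$, and the same comparison gives $\beta(c)\equiv ru(c)$.

Let $\beta_1$ be the embedding obtained from another pair. Then $\beta_1\equiv s\beta$ for some $s\in k^\times$. Writing $b=\beta(t)$ and $\beta_1(t)=sb+s_0$ with $s_0\in k$, we have $(sb+s_0)^2\equiv sb^2$. Since $b$ is transcendental, $s=1$ and $s_0=0$. Thus $\beta$, and hence $r$, is independent of the pair. We multiply $u$ and all $f'$ by $r$, which does not change $\beta$, and identify $L$ with $\beta(L)$.

Now $p$ is monic, so $\psi(X^2)\equiv\widehat f^{\,2}$ for some $\widehat f\in f'+k$. The element in \eqref{eq-sq} is congruent to $(\widehat f+c)^2+\delta$, where $\delta=\psi(2cX)-2c\widehat f$ is a constant. It lies in $k[\widehat f+c]$, so $\delta\equiv0$. This proves \eqref{eq-c} for our pair, and the case $a=t$ shows uniqueness of $\widehat f$.

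Any other admissible pair $(f,g_1)$ has $g_1=sg+Q_0(f)$ with $s\in k^\times$ and $Q_0\in L[X]$. By additivity, $\psi_{f,g_1}(Q)=s\psi(Q/s)$, so \eqref{eq-c} holds for it too. The last assertion follows from $\psi(aX+ac)\equiv a(\widehat f+c)$.
\end{proof}

\begin{lem}\label{lem-d}
For any admissible pair $(f,g)$ and any $(a,b)\in L^2\setminus\{0\}$, we have $\widehat{af+bg}=a\widehat f+b\widehat g$.
\end{lem}

\begin{proof}
For $w=af+bg\neq0$, put $\varepsilon(w)=\widehat w-a\widehat f-b\widehat g$. By \eqref{eq-c}, we have
\[\varepsilon(q+cp)\equiv\varepsilon(q)+c\,\varepsilon(p)\]
for any admissible pair $(p,q)$ in $Lf+Lg$ and any $c\in L$. In particular, $\varepsilon(g+cf)$ and $\varepsilon(f+cg)$ lie in $k$.

Let $a\in L\setminus k$. Choose $b\in L$ so that $1$, $b$ and $ab$ are linearly independent over $k$; a high power of $t$ will do. With $d=(b-1)/(1+ab)$, we have
\[f+b(g+af)=g+(1+ab)(f+dg).\]
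It follows that $b\,\varepsilon(g+af)\equiv(1+ab)\,\varepsilon(f+dg)$, and linear independence gives $\varepsilon(g+af)=0$.

Thus $\widehat{g+af}=\widehat g+a\widehat f$ for every admissible pair and every $a\in L\setminus k$. The case $a\in k$ follows by writing $a=t+(a-t)$. The lemma follows because $SL(2,L)$ is generated by elementary matrices and is transitive on non-zero vectors.
\end{proof}

\begin{lem}\label{lem-e}
For any admissible pair $(f,g)$ and any $Q\in L[X]$, we have $\widehat{g+Q(f)}=\widehat g+Q(\widehat f)$.
\end{lem}

\begin{proof}
Define $\chi(Q)\in K'[X]$ by
\[\widehat{g+Q(f)}=\widehat g+(Q+\chi(Q))(\widehat f).\]
For $a\in L^\times$, the pair $(af,a^{-1}g)$ is admissible. By Lemma \ref{lem-d}, the lifts of $a^{-1}g+a^{-1}Q(f)$ and $a^{-1}g$ differ by $a^{-1}(Q+\chi(Q))(\widehat f)$. Applying Lemma \ref{lem-b} to this pair, we see that $\chi$ is additive modulo $ak$, and that
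\begin{equation}\label{eq-e}
\chi(a\,k[aX+c])\subset a\,k[aX+c]\quad\text{for all }c\in L.
\end{equation}
Since $k\cap tk=0$, the map $\chi$ is additive.

By Lemmas \ref{lem-c} and \ref{lem-d}, $\chi$ vanishes in degrees at most one. Let $n\geq2$, and assume that it vanishes in degrees less than $n$. Put $\eta(w)=\chi(wX^n)$ for $w\in L$. For all $a\in L^\times$ and $c\in L$, we have $\eta(a^{n+1})=\chi(a(aX+c)^n)$. Using \eqref{eq-e} with $c=0$ and $c=t$, we get
\[\eta(a^{n+1})\in a\,k[aX]\cap a\,k[aX+t]=ka.\]
The monomial $a^nb$ is a rational linear combination of the powers $(a+jb)^{n+1}$ with $0\leq j\leq n+1$. Therefore $\eta(a^nb)\in ka+kb$ for all $a,b\in L$. For $w\neq0$ and every positive integer $N$, this gives
\[\eta(w)\in k\,t^N+k\,w\,t^{-nN}.\]
If $\eta(w)$ were non-zero, its degree as a rational function of $t$ would be $N$ or $\deg w-nN$ for every large $N$. This is impossible. Hence $\eta=0$, and the induction is complete.
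\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ext}]
By (E1), we have $k[\widehat x,\widehat y]=k[x,y]$. Define $\theta\in G(k)$ by $\theta x=\widehat x$ and $\theta y=\widehat y$. Consider the coordinate systems $(f,g)$ of $k[x,y]$ with $\widehat f=\theta f$ and $\widehat g=\theta g$. By Lemma \ref{lem-e}, this set is closed under adding to one entry a polynomial in the other. It therefore contains $(\gamma x,\gamma y)$ for every $\gamma\in S(k)$. Hence $\varphi[f]=[\theta f]$ for every coordinate $f$ of $k[x,y]$, and $\varphi$ agrees with $\theta$ on $T(k)$. Undoing the identification of $k'$ with $k$, we obtain the desired element of $I(k,k')$.
\end{proof}

\section{Coupling rigidity}\label{sec-rigid}

For countable fields, $I(k,k')$ is a Polish space and $G^*(k)$ is a totally disconnected Polish group under pointwise convergence. The subgroups $S(k)$ and $G(k)$ are discrete and normal. The preceding sections combine to give the following.

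\begin{thm}\label{thm-coup}
Let $\Gamma$ and $\Lambda$ be intermediate groups over countable fields $k$ and $k'$, and let $\Sigma$ be a coupling of them. Then there is a Borel map $\Phi\colon\Sigma\to I(k,k')$ with $\Phi(\gamma\lambda z)=\lambda\Phi(z)\gamma^{-1}$ for all $\gamma\in\Gamma$, $\lambda\in\Lambda$ and a.e.\ $z\in\Sigma$.
\end{thm}

\begin{proof}
The natural map $I(k,k')\to\iso(T,T')$ is continuous, and is injective by Lemma \ref{lem-fix} (iv). It is thus a Borel isomorphism onto a Borel set. By Theorem \ref{thm-ext}, the complement of this set contains no extendable isomorphism. By Proposition \ref{prop-ext}, its inverse image under the map in Proposition \ref{prop-tree} is null.
\end{proof}

\subsection{Proofs of the main theorems}

We use Furman's representation theorem \cite{furman-mer} in the following form.

\begin{thm}[{\cite[Theorem 3.5]{kida-ama}}]\label{thm-furman}
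Let $\Gamma$ be a countable subgroup of a standard Borel group $H$. Suppose that every coupling of $\Gamma$ with itself has an almost equivariant Borel map into $H$, and that the Dirac measure at the identity is the only probability measure on $H$ invariant under conjugation by $\Gamma$. Then for any coupling $\Sigma$ of $\Gamma$ and a countable group $\Lambda$, there are a homomorphism $\rho\colon\Lambda\to H$ and a Borel map $\Phi\colon\Sigma\to H$ with
\begin{equation}\label{eq-f}
\Phi(\gamma\lambda z)=\rho(\lambda)\Phi(z)\gamma^{-1}\quad\text{for }\gamma\in\Gamma,\ \lambda\in\Lambda\text{ and a.e.\ }z\in\Sigma.
\end{equation}
\end{thm}

This applies to any intermediate group $\Gamma$ with $H=G^*(k)$. The first assumption is Theorem \ref{thm-coup}. For the second, take a probability measure invariant under conjugation, and a plane $v$. Its image under $\theta\mapsto\theta v$ is $\Gamma_v$-invariant, and hence is concentrated on $v$. Thus almost every $\theta$ fixes all planes, and is trivial by Lemma \ref{lem-fix} (iv).

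Note that \eqref{eq-f} is preserved when $(\Phi,\rho)$ is replaced by $(\theta^{-1}\Phi,\theta^{-1}\rho\,\theta)$ with $\theta\in H$. The next lemma is standard.

\begin{lem}\label{lem-atom}
Suppose that \eqref{eq-f} holds and that $\Omega=\Phi^{-1}(e)$ has positive measure. Then $\ker\rho$ is finite, and $\Gamma\cap\rho(\Lambda)$ has finite index in both $\Gamma$ and $\rho(\Lambda)$.
\end{lem}

\begin{proof}
The set $\Omega$ meets each $\Gamma$-orbit at most once, so it has finite measure. It is invariant under $\ker\rho$, which is therefore finite. For $\gamma\in\Gamma$ and $\lambda\in\Lambda$, we have
\begin{equation}\label{eq-vol}
m\bigl(\Phi^{-1}(\rho(\lambda)\Gamma)/\Gamma\bigr)=m(\Omega),\qquad m\bigl(\Phi^{-1}(\rho(\Lambda)\gamma)/\Lambda\bigr)=m(\Omega)/|\ker\rho|.
\end{equation}
Since $\Sigma/\Gamma$ and $\Sigma/\Lambda$ have finite measure, there are only finitely many cosets of each kind.
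\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
The ``if'' part is clear. Conversely, let $\Sigma$ be an ergodic coupling and $\Phi$ the map in Theorem \ref{thm-coup}. The restriction of $\Phi(z)$ to $k$ is invariant under $\Gamma\times\Lambda$, and so is essentially constant. Thus $\Phi$ takes countably many values, and one of them, say $\theta$, is taken on a set of positive measure. We apply Lemma \ref{lem-atom} to $\theta^{-1}\Phi$ and $\rho(\lambda)=\theta^{-1}\lambda\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
If $k$ is finitely generated, then $G^*(k)$ is countable. Assertion (ii) then follows from Theorem \ref{thm-furman} and Lemma \ref{lem-atom}.

We prove (i). Put $S=S(k)$, let $\Sigma$ be an ergodic coupling of $S$ and $\Lambda$, and take $\rho$ and $\Phi$ as in \eqref{eq-f}. Let $\pi$ be the projection onto the Polish group $G^*(k)/S$. The map $\pi\Phi$ sends the measure on $\Sigma/S$ to a finite measure invariant under left multiplication by $\pi\rho(\Lambda)$. If a compact set $D$ carries more than half of its mass, then $\pi\rho(\Lambda)\subset DD^{-1}$. The closure $C$ of $\pi\rho(\Lambda)$ is therefore compact.

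By ergodicity, the coset $C\pi\Phi(z)$ is essentially constant. After replacing $(\Phi,\rho)$ as above, we may assume that $\Phi$ is valued in $H=\pi^{-1}(C)$. This group is locally compact and contains $S$ as a cocompact normal lattice. The measure $\Phi_*m$ is $S$-invariant and induces a Haar measure on $C$, so it is a Haar measure on $H$.

For a compact open subgroup $V$ of $H$, the group $\rho^{-1}(V)$ preserves the set $\Phi^{-1}(V)$ of finite positive measure, and hence is finite. Thus $\ker\rho$ is finite and $\rho(\Lambda)$ is discrete. The inverse image under $\Phi$ of a fundamental domain for $\rho(\Lambda)$ meets each $\Lambda$-orbit in $|\ker\rho|$ points. It follows that $\rho(\Lambda)$ is a lattice in $H$.

Let $k_1$ be a finitely generated subfield of $k$. The elements of $H$ fixing $k_1[x,y]$ pointwise form an open subgroup, which centralizes $S(k_1)$ and meets $S$ trivially. Choose in it a compact open subgroup $V$ meeting $\rho(\Lambda)$ trivially. The intersection of $\rho(\Lambda)$ with the open subgroup $S(k_1)\times V$ is a lattice in that subgroup. It projects injectively onto a finite index subgroup of $S(k_1)$, which must be $S(k_1)$ itself. It is thus the graph of a homomorphism from $S(k_1)$ into the profinite group $V$. Such a homomorphism is trivial, and we get $S(k_1)\leq\rho(\Lambda)$.

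Since $k_1$ is arbitrary, we have $S\leq\rho(\Lambda)$. Both groups are lattices in $H$, so the index is finite. In particular, $C$ is finite and $H=\rho(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-w}]
Ioana \cite[Theorem 1.1]{ioana} proved the following. Let $\Gamma=\Gamma_1*_B\Gamma_2$ with $[\Gamma_1:B]\geq2$ and $[\Gamma_2:B]\geq3$, and suppose that finitely many conjugates of $B$ have finite intersection. Then for any free ergodic probability-measure-preserving action $\Gamma\act X$, the factor $L^\infty(X)\rtimes\Gamma$ has a unique Cartan subalgebra up to unitary conjugacy. By Lemma \ref{lem-fix} (iii), this applies to $S=S(k)$. By \cite{fm}, we may thus assume that the two actions are orbit equivalent.

The orbit equivalence gives an ergodic coupling $\Sigma$ with $\Sigma/\Lambda\simeq X$, $\Sigma/S\simeq Y$ and $m(\Sigma/\Lambda)=m(\Sigma/S)$ (see \cite{furman-oer}). By the previous proof, we may assume that $\Phi$ is valued in $\rho(\Lambda)\geq S$, and then $\Omega=\Phi^{-1}(e)$ has positive measure. By \eqref{eq-vol},
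\[[\rho(\Lambda):S]\,m(\Omega)=m(\Omega)/|\ker\rho|.\]
Hence $\rho$ is an isomorphism onto $S$, and $\Omega$ is a fundamental domain for both groups. The action of $\lambda$ on $\Omega\simeq Y$ and that of $\rho(\lambda)$ on $\Omega\simeq X$ are both given by $(\rho(\lambda),\lambda)\in S\times\Lambda$. The two actions are therefore conjugate.
\end{proof}

\subsection{Concluding remarks}

Applying Theorem \ref{thm-coup} to countable couplings, we see that any isomorphism between finite index subgroups of intermediate groups is conjugation by a ring isomorphism. The theorem of D\'eserti and of Kraft and Stampfli for the plane thus holds over every countable field of characteristic zero. Our arguments use the characteristic in Lemma \ref{lem-fix} and in Sections \ref{sec-form} and \ref{sec-ext}, and say nothing about fields of positive characteristic.

We end by showing that some assumption on $k$ is needed in Theorem \ref{thm-rigid} (ii).

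\begin{prop}\label{prop-sharp}
If $k=\mathbb{Q}(t_1,t_2,\ldots)$ is the rational function field in infinitely many variables, then $G(k)$ is not ME rigid.
\end{prop}

\begin{proof}
Let $C=\prod_i\mathbb{Z}/2\mathbb{Z}$ act on $k[x,y]$ by changing the signs of the $t_i$. The orders of vanishing along $t_i=0$, taken modulo two, define a $C$-invariant homomorphism $\xi\colon k^\times\to C$ with infinite image. Writing $J$ for the Jacobian, we obtain a subgroup
\[\Lambda=\{\,g\,\xi(J(g))\mid g\in G(k)\,\}\]
of the locally compact group $G(k)\rtimes C$. The compact open subgroup $C$ is a fundamental domain for both $G(k)$ and $\Lambda$. They are thus lattices in one group, and are ME.

Every finite index subgroup of $G(k)$ or $\Lambda$ contains $S(k)$. It has no non-trivial finite normal subgroup, by the paragraph following Theorem \ref{thm-furman}. The substitutions \eqref{eq-gen} are commutators with a translation, so $S(k)$ is perfect. It is therefore the second derived subgroup of each of these finite index subgroups.

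If $\Lambda$ were virtually isomorphic to $G(k)$, then $\Lambda/S(k)\leq k^\times\rtimes C$ would have an abelian subgroup of finite index. Such a subgroup contains an element whose $C$-component changes the sign of some $t_i$. It also contains $((1+t_i)^n,e)$ for some $n\geq1$. These two elements do not commute, which is a contradiction.
\end{proof}

\end{document}
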